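\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Lc}{\mathbb{L}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{remarque}[theo]{Remark}

\begin{document}

\title{Non-uniqueness of complete Ricci flows in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complete metric on $\R^3\times S^1$ which is the initial value of uncountably many smooth complete Ricci flows, each with bounded curvature at every positive time. Uniqueness of complete Ricci flows therefore fails in every dimension $n\geq4$. The example is a thin tube which is consumed by a cigar. Twisting the tube amplifies any delay of the cigar, and this allows a delay to come in from spatial infinity.
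\end{abstract}

\maketitle

\section*{}

On a closed manifold, a Ricci flow is determined by its initial metric. On a complete noncompact manifold, Chen and Zhu \cite{CZ} proved uniqueness among flows of bounded curvature. Kotschwar \cite{Ko} gave another proof which allows some unbounded curvature, and Lee \cite{Lee} recently treated all flows with $|\Rm|\leq C/t$. There are also results in which nothing is assumed about the flows except completeness. Topping \cite{To1} proved uniqueness on every surface. Chen \cite{Ch} proved it for certain initial metrics in dimension $3$, and Huang and Peng \cite{HP} proved short-time uniqueness in all dimensions when the initial metric has Ricci curvature bounded below and positive injectivity radius.

The examples of non-uniqueness in the literature involve incomplete metrics \cite{To2} or singular initial data \cite{AK}. This leaves two basic questions.

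\medskip
\textbf{Q1:} Is a smooth complete Ricci flow on $M\times[0,T]$ determined by its initial metric?

\textbf{Q2:} Is this true at least among flows whose curvature is bounded on $M\times[t,T]$ for every $t>0$?
\medskip

We show that both answers are negative from dimension $4$ on.

\begin{theo}\label{main}
Let $n\geq4$. There are a smooth complete metric $g_0$ on $M=\R^{n-1}\times S^1$, a time $T>0$ and smooth Ricci flows $G_\sigma(t)$ on $M\times[0,T]$, $\sigma\in[0,1]$, such that
\begin{enumerate}
\item $G_\sigma(0)=g_0$ and every $G_\sigma(t)$ is complete,
\item $|\Rm_{G_\sigma(t)}|\leq Ct^{-2p}$, where $p$ is an absolute constant,
\item if $\sigma\neq\sigma'$, then $G_\sigma(t)\neq G_{\sigma'}(t)$ for arbitrarily small times $t$.
\end{enumerate}
\end{theo}

It suffices to treat $n=4$ and take products with Euclidean spaces. The case $n=3$ is not settled here (see Remark \ref{three}).

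Our starting point is an idea of Song \cite[Section 2]{So}. Twisting a neck by a warping function does not change the area of its cross-sections, but it changes the rate at which this area evolves. By stretching a tube and twisting only parts of it, he gives different life spans to regions that look alike.

We apply this to a collapsed tube closed by a cigar. The cigar consumes area at the rate $4\pi$, so the life span of a piece of the tube is proportional to its area. If a twist makes this area grow, a cigar which arrives late finds more to consume, and its delay is amplified. In dimension $4$ the tips of the cigars form a surface $N$, which we call the front, and the delay solves a heat equation on $N$. The front moves so fast that we can prescribe its metric almost freely as a function of time. By alternately amplifying the delay and contracting part of $N$, we let a delay travel from infinity in finite time, while no point of $M$ does so.

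Several other ingredients have earlier sources. Thin cigars were used to build unusual flows on surfaces by Giesen and Topping \cite{GT}. Our twisted pieces are warped products of the kind studied by Lott and Sesum \cite{LS}. The scalar curvature was used as a barrier for the linearized flow by Anderson and Chow \cite{AC}, and by Bamler and Kleiner \cite{BK}. Deriving non-uniqueness from an instability concentrated at $t=0$ is familiar in fluid mechanics \cite{ABC}.

The paper is organized as follows. Section 1 contains a stability lemma and some facts about the cigar. In Section 2 we construct the twisted piece. In Section 3 we assemble the tube and obtain a flow up to errors of infinite order. In Section 4 we study the delay and prove Theorem \ref{main}.

\section{Preliminaries}

\subsection{Approximate Ricci flows}

For a family of metrics $g(t)$ and vector fields $Z(t)$, set
$$E(g,Z)=-2\Ric_g+\Lie_Zg-\partial_tg.$$
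If $E=0$ and the flow $\Phi_t$ of $-Z$ exists, then $\Phi_t^*g$ is a Ricci flow. Let $X(h)$ be the DeTurck vector field of $g+h$ relative to $g$. Then
\begin{equation}\label{deturck}
E(g+h,Z+X(h))=E(g,Z)-\LL h+Q(h),\qquad \LL=\partial_t-\Lie_Z-\Delta_L,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian and $Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, with coefficients smooth in $h$. We use freely the maximum principle, local parabolic estimates and Gaussian decay on manifolds of bounded geometry, as well as the fact that the Ricci--DeTurck flow continues while $|h|$ is small \cite{Sh,Si}.

Let $\Pi$ be the curvature tensor of $S^2\times\R^2$, with $e_1,e_2$ tangent to the unit sphere.

\begin{lemme}\label{stab}
Let $p\geq1$. Let $(g,Z)$ be smooth on $M^4\times[0,T]$, with $g$ complete, and assume for $t>0$:
\begin{enumerate}
\item[(a)] $\operatorname{inj}\geq t^p/C$, $|\nabla^i\Rm|\leq C_it^{-(i+2)p}$ and $|\nabla^iZ|\leq C_it^{-(i+1)p}$;
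\item[(b)] at each point, in some orthonormal frame, $\Rm=K\Pi+S$ with $K\geq0$,
$$|S|^2\leq C_*(K/t+1/t^2),\qquad |S_{1212}|+|S_{3434}|\leq C_*/t.$$
\end{enumerate}
If $m\geq m_0(p,C_*)$ and $|\nabla^iE(g,Z)|\leq C_it^m$ for all $i$, then after decreasing $T$ there is a smooth $h$ on $M\times[0,T]$ with
$$E(g+h,Z+X(h))=0,\qquad h(0)=0,\qquad |\nabla^ih|\leq C_it^{m-(i+2)p}.$$
It has all the symmetries of $(g,Z)$.
\end{lemme}

\begin{proof}
Constants in this paragraph depend only on $C_*$. For large $C'$, the function $\hat R=R+C'/t$ is at least $K+1/t$. The action of $\Pi$ on symmetric $2$-tensors has the simple top eigenvalue $1$, with eigenvector $e_1^2+e_2^2$, and its other eigenvalues are $0$ and $-1$. Second order perturbation theory and (b) give
$$2\Rm(h,h)\leq(2K+C/t)|h|^2.$$
Let $s$ be the trace of $\Ric(S)$ over $e_1,e_2$. Then $R=2K+2s+O(1/t)$, so
$$2|\Ric|^2\geq4K^2+4Ks\geq(2K-C/t)\hat R.$$
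Hence for small $t$ we have $(\partial_t-Z-\Delta)\hat R\geq(2K-C/t)\hat R$.

Solve the equation from a time $t'>0$ with $h(t')=0$. As long as $|h|\leq t^m\hat R$, local estimates at the scale $t^p$ give the stated derivative bounds, and $|Q(h)|\leq Ct^{2m-6p}$. Therefore
$$(\partial_t-Z-\Delta)|h|\leq(2K+C/t)|h|+C''t^m.$$
For $m$ large and $T$ small, $\frac12t^m\hat R$ is a supersolution. So the bound holds up to time $T$. Now let $t'\to0$. On compact sets the local estimates are uniform up to the initial time, so the limit is smooth on $M\times[0,T]$.
\end{proof}

\subsection{The cigar}

For $\zeta\geq0$ put $F=1-e^{-\zeta}$. The cigar is
$$g_\Sigma=F^{-1}d\zeta^2+4F\,d\theta^2.$$
Its Gauss curvature is $e^{-\zeta}/2$, and $\Lie_{F\partial_\zeta}g_\Sigma=e^{-\zeta}g_\Sigma$. On its product with $\R^2$, a smooth symmetric tensor which is invariant under $O(2)$ and under translations has the form
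\begin{equation}\label{form}
h=u\,g_\Sigma+q\,d\zeta^2+d\zeta\odot\beta+k.
\end{equation}
Here $u,q$ are scalars, $\beta,k$ are tensors on $\R^2$, and all are smooth in $\zeta\geq0$. We say that $h$ is \emph{tangent to $\Sigma$} if $\beta=k=0$. Define
$$\Lc=\Delta_L+\Lie_{F\partial_\zeta}=\Delta+\nabla_{F\partial_\zeta}+2\Rm,\qquad \mass(h)=\int_0^\infty\tr_\Sigma h\,d\zeta.$$
We call $\mass(h)$ the mass of $h$. The operator $\Lc$ preserves the pure trace part on $\Sigma$, the traceless part on $\Sigma$, and the parts $\beta$ and $k$. With $U=\tr_\Sigma h$,
\begin{equation}\label{trace}
\tr_\Sigma\Lc h=(F(U'+U))'.
\end{equation}

\begin{lemme}\label{inverse}
Among tensors \eqref{form} whose coefficients are $O(e^{-3\zeta/4})$ with all derivatives, $\Lc$ has a bounded linear right inverse on the subspace of mass zero. This inverse preserves the four parts.
\end{lemme}

\begin{proof}
For the trace part, integrate \eqref{trace} twice from $\zeta=0$. On the other parts $\Rm(h,h)\leq0$, and
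$$(\Delta+F\partial_\zeta)e^{-3\zeta/4}\leq-\tfrac3{16}e^{-3\zeta/4}.$$
Solve on an exhaustion with this barrier and apply elliptic estimates.
\end{proof}

\section{A twisted piece whose axis grows quickly}

\begin{lemme}\label{core}
For every $\Lambda$ there is a complete Ricci flow $\mathsf h(t)+a(t)^2d\xi^2$ on $\R^2\times\R$, $t\in[0,1]$, of bounded curvature and invariant under rotations of $\R^2$ and translations in $\xi$, such that
\begin{enumerate}
\item outside a compact subset of $\R^2$, $\mathsf h(0)$ is Euclidean and $a(0)=1$,
\item $a(t)$ is radially nondecreasing and has a nondegenerate minimum at the origin,
\item $\partial_t\log a\geq\Lambda$ at the origin at time $1$.
\end{enumerate}
\end{lemme}

\begin{proof}
Put $\alpha=\log a$ and write $\mathsf h=ds^2+f^2d\phi^2$. Up to diffeomorphisms fixing the origin, the flow is
$$\partial_t\mathsf h=-2K\mathsf h+2\,d\alpha\otimes d\alpha,\qquad\partial_t\alpha=\Delta\alpha.$$
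The maximum principle preserves $|\nabla\alpha|\leq1$, $f_s\geq0$ and $\alpha_s\geq0$. The strong maximum principle for $\alpha_s/s$ preserves (2). In particular $\alpha(0,t)$ is nondecreasing in $t$.

Starting from bounded geometry, no singularity occurs in finite time (compare \cite{LS} and \cite[Section 4]{So}). Indeed, a blow-up limit would be a nonflat noncollapsed ancient solution \cite{Pe}. It would split off the $\xi$-direction because $|\nabla\alpha|\leq1$. The other factor would be a compact surface, which is impossible since the base is a plane.

We first use a cylindrical end. For small $d>0$, let $f$ be nondecreasing with $f=d$ for $s\geq2d$. Let $\alpha$ increase from $-d^{-1/4}$ to $0$ on $[0,2d^{-1/4}]$ and vanish afterwards, with $|\nabla\alpha|\leq1$ and $\alpha_{ss}(0)>0$. We can arrange $|\Rm|\leq Cd^{-2}$. The bound $f\leq d$ is preserved, since $f_t=f_{ss}$.

The weighted area $I=-\int\alpha\,dA$ is nonnegative, and $I(0)\leq4\pi d^{1/2}$. Using $K=-f_{ss}/f$ we get
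$$I'\leq I+2\int\alpha K\,dA=I+4\pi\Big(\alpha(0,t)+\int\alpha_sf_s\,ds\Big)\leq I+4\pi(\alpha(0,t)+d).$$
Hence $\alpha(0,1)>-1$, for otherwise $I$ would become negative. On the other hand $\alpha(0,t')\leq C-d^{-1/4}$ at time $t'=d^2/C$. Since $d^{-1/4}\gg\log(1/t')$, for small $d$ there is a time $t_*\leq1$ at which $t\,\partial_t\alpha(0,t)>2\Lambda$.

Now open the cylinder into a Euclidean end, farther and farther away and more and more slowly. Every pointed limit of these metrics is flat or is the metric above. So their flows converge to the previous one on $[0,1]$, by the continuity argument of \cite[Section 1.1]{So}. Take one far along the sequence and rescale $t_*$ to $1$.
\end{proof}

\section{Construction of the thin tube}

The constants $p\geq20$ and $\Lambda$ will be fixed in Section 4. All other constants may depend on them, unless they are called absolute.

\subsection{The outer metric}

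Let $N=\R\times(\R/20\mathbb Z)$, with coordinates $x=(y,w)$. For large integers $j$ set
$$t_j=e^{-4j},\qquad y_j=12j,\qquad o_j=(y_j,0).$$
We call $[t_j,t_{j-1}]$ the $j$-th \emph{stage}; note that $t_{j-1}>54t_j$. During this stage, $r$ denotes the Euclidean distance to $o_j$. We first build the tube without its cap, on $[0,2]_\tau\times N\times S^1_\theta$. The coordinate $\tau$ is the time at which a point will be consumed.

Let $\varrho(y)$ be smooth, positive and nonincreasing, constant for $y\leq-1$ and equal to $e^{-20-y/3}$ for $y\geq0$. Let $\Theta(s)\geq s$ be smooth and nondecreasing, equal to $1$ for $s\leq1/2$ and to $s$ for $s\geq2$. Put
$$\vartheta=\varrho\,\Theta(\tau/\varrho),\qquad\rho=\vartheta^p,\qquad\omega=d\tau/\rho.$$
Thus $\vartheta\geq\tau$, with equality if $\tau\geq t_j$ and $y\geq y_j-40$. Our metrics are defined for $\tau-\vartheta\leq t\leq\tau$.

\medskip
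\textbf{Contractions.} Fix cutoff functions with values in $[0,1]$ as follows.
\begin{itemize}
\item $\eta_1$ is supported in $(20,30)$ and equals $1$ on $[22,28]$.
\item $\eta_2$ is supported in $(23,27)$ and equals $1$ exactly on $[24,25]$.
\item $\chi_1(s)$ is supported in $20\leq|s|\leq25$ and equals $1$ for $21\leq|s|\leq24$.
\item $\chi_2(s)$ is supported in $|s|\leq23$ and equals $1$ for $|s|\leq22$.
\end{itemize}
With $\eta_i$ evaluated at $\tau/t_j$ and $\chi_i$ at $y-y_j$, set in the $j$-th stage
$$g_N(\tau)=t_j^{\eta_2\chi_2}\big(t_j^{-2\eta_1\chi_1}dy^2+dw^2\big).$$
Let $g_N$ be Euclidean for all other $\tau$. We thus stretch two flanks and then contract the region between them by the factor $\sqrt{t_j}$. Where $|\partial_y|<1$, the metric is flat and changes by homotheties. Hence the curvature of $g_N$ and the tensor $\vartheta\partial_\tau g_N$ are bounded by powers of $|\log\vartheta|$, together with all their derivatives under $\nabla^{g_N}$ and $\vartheta\partial_\tau$.

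\medskip
\textbf{Twists.} Choose $L_0\leq1$ such that the initial data in Lemma \ref{core} are trivial outside the disc of radius $1/(2L_0)$. In the $j$-th stage let $L(\tau)=\sqrt\tau$ for $7\leq\tau/t_j\leq13$ and $L=L_0$ for $\tau/t_j\notin(6,14)$. In between, interpolate $\log L$ with a fixed cutoff function of $\tau/t_j$.

Let $(\mathsf h,a)$ now denote the flow of Lemma \ref{core}, parabolically dilated by $L(\tau)$ and centered at $o_j$. Let $a_0(\tau)$ be the value of $a$ at $o_j$ at time $t=\tau$. Let $\psi(\tau,\cdot)$ be a radially increasing function with $|d_N\psi|^2_{\mathsf h}=1-a_0^2/a^2$ at time $t=\tau$. It is smooth by Lemma \ref{core} (2). Put
$$\gamma^{tw}=\mathsf h+(a/a_0)^2(\omega-d_N\psi)^2.$$
For this metric $|\nabla\tau|=\rho$ at $t=\tau$.

Let $\chi(\tau/t_j,r)$ be a cutoff supported in $(1,19)\times[0,5)$ and equal to $1$ on $[2,18]\times[0,4]$. Define
$$\gamma^0=\chi\gamma^{tw}+(1-\chi)(\omega^2+g_N)+4\ell^2d\theta^2,$$
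where $\ell$ is the value of $|\nabla\tau|$ at $t=\tau$.

For any $O(2)$-invariant metric $\gamma$ on the tube we write
$$\gamma=\mathsf n^2+\gamma_N+4\ell^2d\theta^2,\qquad\mathsf n=\frac{d\tau}{|\nabla\tau|},\qquad\nu=\frac{\nabla\tau}{|\nabla\tau|^2}=\partial_\tau+Y,\qquad\mu=\frac\ell{|\nabla\tau|}.$$
Here $\gamma_N$ annihilates $\nu$. For $\gamma^0$ we have $\mu=1$ at $t=\tau$. The corresponding field $Y^0$ at $t=\tau$ is radial, points outwards and is supported in the discs $r<5$. Where $\chi=1$ it equals $\nabla\psi/\rho$, so its length is comparable to $\min(1,r/L)/\rho$.

\medskip
\textbf{Orders.} For $s\in[1,2]$ let
$$\K_s=\bigcup_j\{|\tau/t_j-10|\leq4+s,\ r\leq s\}.$$
Consider a tensor on $N$ depending on $(\tau,t)$. Apply to it any number of the operators $\vartheta\partial_\tau$, $\vartheta\partial_t$, and $i$ covariant derivatives of $g_N$. The tensor has \emph{order $k$}, or lies in $S^k$, if for every $\varepsilon>0$ the result is $O(\vartheta^{k-\varepsilon-i/2})$ everywhere and $O(\vartheta^{k-\varepsilon})$ outside some $\K_s$ with $s<2$. It is \emph{slow} if the second bound holds everywhere, and \emph{negligible} if it has every order. Tensors on the tube are measured by their components in the coframe $\omega$, $\rho\,d\theta$.

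We have $\gamma^0\in S^0$. Indeed $L\geq\sqrt\tau$, and for $r\geq1$ the dilated flow is trivial up to $O(e^{-1/(C\tau)})$.

Three conventions apply to the iterations below. Each step may enlarge $s$, but by as little as we like, so $s$ stays below a fixed number less than $2$. Corrections are cut off where $\vartheta$ is not small, and are summed asymptotically by Borel's lemma. Everything is rotationally symmetric about $o_j$ for $r\leq6$ and $\tau/t_j\in(1,19)$.

\subsection{Correcting the outer metric}

An \emph{outer solution} is a metric $\gamma\in\gamma^0+S^1$ for which $E(\gamma,0)$ is negligible.

\begin{lemme}\label{outer}
Let $\gamma\in\gamma^0+S^1$ and $E(\gamma,0)\in S^k$, $k\geq0$. Then $\gamma$ can be corrected by a tensor of order $k+1$ to an outer solution. At $t=\tau$ the correction vanishes outside $\K_2$.
\end{lemme}

\begin{proof}
Suppose that $\gamma$ and its error are slow outside $\K_s$. Split the error as $E_1+E_2$, with $E_1$ supported in a slightly larger $\K_{s'}$ and $E_2$ vanishing on $\K_s$.

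Add $\int_\tau^tE_2\,dt'$ to $\gamma$. This has order $k+1$. On its support a derivative along $N$ costs nothing, and a unit derivative in $\tau$ costs $\rho/\vartheta$. So the new error has order $k+1$.

For $E_1$, freeze $\tau$ and regard $\omega$ and $\rho\,d\theta$ as closed forms. Then $\gamma^0$ becomes the product of the dilated flow with a circle, written in the coordinate $\xi+\psi$ up to a constant factor. It has bounded geometry at the scale $\sqrt\tau$. Solve $\partial_th=\Delta_Lh+E_1$ on it, for $0\leq t\leq\tau$, with $h(0)=0$. Then add to $h$ the Lie derivative of the frozen metric along $-\int_0^tX'(h)\,dt'$, where $X'$ is the linearization of $X$. The sum solves the linearized Ricci flow with source $E_1$.

Parabolic estimates, applied also to the equations differentiated in $\tau$, show that this sum has order $k+1$. By Gaussian decay it can be cut off just outside $\K_{s'}$ with negligible error. The terms we ignored contain $\gamma-\gamma^0$, a second factor $h$, or a unit derivative in $\tau$. They have order at least $k+1$. Now iterate.
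\end{proof}

The error of $\gamma^0$ has order $0$. Where $\chi=1$ it comes only from derivatives in $\tau$, so there it has order $p-3/2$. The treatment of $E_2$ is local and does not change $\gamma$ at $t=\tau$. We therefore obtain an outer solution with $\log\mu|_{t=\tau}\in S^{p-1/2}$.

We shall need the following transport estimate in the region $\chi=1$:
\begin{equation}\label{transport}
f\in S^k\text{ radial},\quad Y^0\cdot\nabla u=f,\quad u=f=0\text{ at }o_j\quad\Longrightarrow\quad u\in\rho S^k.
\end{equation}
Indeed $|f|\leq C\vartheta^{k-\varepsilon}\min(1,r^2/\vartheta)$, so the integral of $|f|/|Y^0|$ in $r$ is $O(\rho\vartheta^{k-2\varepsilon})$. Derivatives are estimated in the same way, using that $f$ is even in $r$.

\begin{lemme}\label{control}
Let $\gamma$ be an outer solution and $D(\tau,x)\in S^k$, $k\geq2$. There is an outer solution in $\gamma+S^{k-1/2}$ for which $\log\mu|_{t=\tau}$ is increased by $D$, modulo $S^{k+1/2}$. At $t=\tau$ and outside the discs $r\leq3$, only $\ell$ is changed.
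\end{lemme}

\begin{proof}
Write $D=D_1+D_2$, with $D_1$ supported in $\K_2$ and $D_2$ slow. Solve $Y^0\cdot\nabla u=D_1-D_1(\tau,o_j)$ by \eqref{transport}, and cut $u$ off between $r=2$ and $r=3$. Then $f=D-Y^0\cdot\nabla u$ is slow of order $k$.

Add $\Lie_{u\partial_\tau}\gamma$ to $\gamma$, and multiply $\ell$ by $e^f$. The first change has order $k-1/2$. Together they increase $\log\mu$ by $Y^0\cdot\nabla u+f=D$, modulo $S^{k+1/2}$.

By diffeomorphism invariance, the first change creates only a quadratic error, of order $2k-2$. The second creates an error of order $k-1/2$, because $f$ is slow and enters only through its derivatives. Apply Lemma \ref{outer}.
\end{proof}

\subsection{Closing the tube}

Let $M=\R^2\times N$. On $\R^2$ use the polar angle $\theta$ and the function $z$, equal to a quarter of the squared radius. At time $t$ we identify $\{z>0\}$ with a part of the tube by $\tau=z+t$. For an outer solution $\gamma$, define
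\begin{gather*}
\zeta=\frac{z}{\ell|\nabla\tau|},\qquad F=1-e^{-\zeta},\qquad g_\Sigma=\frac{\mathsf n^2}F+4\ell^2F\,d\theta^2,\\
\A(\gamma)=g_\Sigma+\gamma_N,\qquad Z(\gamma)=\partial_z-(1-F)\nu=F\partial_z-(1-F)Y.
\end{gather*}
Both are smooth across the front $\{z=0\}$. For large $\zeta$, the equation $E=0$ reduces to the Ricci flow equation for $\gamma$.

A tensor is \emph{localized of order $k$}, or lies in $\J^k$, if up to a negligible term it has the form \eqref{form}, with $\mathsf n$ in place of $d\zeta$, and its coefficients are functions of $(\tau,x,\zeta)$ whose $\zeta$-derivatives lie in $e^{-3\zeta/4}S^k$. Localized vector fields are defined in the same way. The region $\zeta\geq\log^2\vartheta$ is negligible for such tensors, so multiplication by powers of $\zeta$ preserves $\J^k$. We let $\Lc$ and $\mass$ act in the variable $\zeta$.

Assume that $\log\mu|_{t=\tau}\in S^{p-1/2}$. Near a point of the front, rescale lengths by $\ell^{-1}$ and use coordinates along the curves of $\nu$. With frozen coefficients, $\A(\gamma)$ is the product of the cigar with $\R^2$, and the drift is $\mu F\partial_\zeta$. Every remaining term contains a derivative of $\gamma$, or a derivative of a coefficient in a variable other than $\zeta$. In rescaled units such a derivative costs at most $\rho\vartheta^{-1/2}$. This includes $\rho^2\nu$, since $|Y|\leq C/\rho$. Consequently
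\begin{equation}\label{frozen}
\begin{split}
\ell^2E(\A(\gamma),Z(\gamma))&\in(\mu-1)e^{-\zeta}g_\Sigma+\J^{p-1/2},\\
\ell^2\LL c&\in-\Lc c+\J^{k+p-1}\qquad(c\in\J^k).
\end{split}
\end{equation}

Moreover, \emph{the error in the first line is tangent to $\Sigma$ modulo $\J^p$}. To see this, note that near the front the unit derivatives of $\log\ell$ and $\log|\nabla\tau|$ have order $0$. So modulo $\J^p$ we only have to consider terms linear in the derivative $\gamma_N'$ of $\gamma_N$ along $\nu$. They have no mixed component. Their component along $N$ is
$$\big(\Delta_\Sigma z-(1-F)\big)\gamma_N',$$
and $\Delta_\Sigma z=(1-F)/\mu$.

\begin{prop}\label{background}
There are an outer solution $\gamma$ and a smooth $O(2)$-invariant pair $(g,Z)$ on $M\times[0,T]$ with the following properties.
\begin{enumerate}
\item $E(g,Z)$ is negligible.
\item For $\tau\leq1$, the tensor $g-\A(\gamma)$ lies in $\J^{p-1/2}$ and is tangent to $\Sigma$ modulo $\J^p$. The field $Z-Z(\gamma)$ lies in $\rho^{-1}\J^{p-1/2}$, and its component along $N$ lies in $\rho^{-1}\J^p$.
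\item $\log\mu|_{t=\tau}\in S^{p-1/2}$. At $t=\tau$ and outside the discs $r\leq3$, we have $Y=Y^0$ and $\gamma_N=\gamma^0_N$.
\item Every $g(t)$ is complete, and (a), (b) of Lemma \ref{stab} hold.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $(\A(\gamma),Z(\gamma))$. Suppose that at some step $\ell^2E\in\J^k$, with $k\geq p-1/2$.

Change $\gamma$ by Lemma \ref{control}, with $D=-\mass(\ell^2E)/2$, keeping the coefficients of all earlier localized corrections. The frozen error depends on $\gamma$ only through $\mu$. So by \eqref{frozen}, $\ell^2E$ changes by $De^{-\zeta}g_\Sigma$ modulo $\J^{k+1/2}$. It now has mass zero modulo that order.

Lemma \ref{inverse} then gives $c\in\J^k$ with $\Lc c=-\ell^2E$ modulo $\J^{k+1/2}$. Add $c$ to the metric and $X(c)$ to the drift. By \eqref{deturck} and \eqref{frozen}, the new error has order $k+1/2$.

Iterating and summing gives (1) and (3). Only the first step has order less than $p$, and there $c$ is tangent to $\Sigma$. The component along $N$ of $X(c)$ for such a $c$ involves no derivative in $\zeta$. This gives (2). For $1\leq\tau\leq2$ we interpolate to a flat product with $Z=\partial_z$, and we put $\vartheta=1$ for $\tau\geq2$. In this region, negligible just means bounded with all derivatives.

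The geometry is bounded at the scale $\rho\geq t^p$, which is (a). For (b), take $e_3,e_4$ tangent to the slices $\{\mathrm{pt}\}\times N$. The first and second unit derivatives of $\gamma$ are $O(\vartheta^{-1/2})$ and $O(\vartheta^{-1})$, with no loss $\vartheta^{-\varepsilon}$. This is clear for $\gamma^0$, and $\gamma-\gamma^0\in S^1$. Together with (2) it gives
$$\Rm_{1212}=\frac{e^{-\zeta}}{2\ell^2}+O\Big(\frac{e^{-3\zeta/4}}{\rho\vartheta}+\frac1\vartheta\Big),\qquad
|\Rm-\Rm_{1212}\Pi|\leq C\Big(\frac{e^{-3\zeta/4}}{\rho\sqrt\vartheta}+\frac1\vartheta\Big).$$
By Young's inequality, $\Rm_{1212}\geq e^{-\zeta}/(4\ell^2)-C/\vartheta$. The slices have intrinsic curvature $O(1/\vartheta)$ and second fundamental form $O(\vartheta^{-1/2})$, so $\Rm_{3434}=O(1/\vartheta)$ by the Gauss equation. Thus (b) holds with $K=\max(\Rm_{1212},0)$.

Finally, $Cg\geq\omega^2+g_N$. Set
$$y^*=y-\sum_j\chi^*(\tau/t_j,y-y_j)(y-y_j),$$
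where $\chi^*$ is supported in $(19,31)\times(-30,30)$ and equals $1$ on $[20,30]\times[-25,25]$. This function is independent of $y$ wherever $g_N$ is contracted, and $\rho\,\partial_\tau y^*$ is bounded. So $(z,y^*)$ is a proper map with bounded gradient, and $g(t)$ is complete for every $t\geq0$.
\end{proof}

\section{Appearance of a second flow}

\subsection{The equation for the delay}

From now on $\LL$ refers to the pair $(g,Z)$ of Proposition \ref{background}. At time $t$, project the region $\zeta\leq2/\vartheta$ onto the front along the curves of $\nu$. We regard localized tensors as functions of $t$, the foot point $x\in N$ and $\zeta$, and we cut them off near $\zeta=1/\vartheta$. Functions on $N$ are extended by this projection.

The tensor $\Ric_g$ solves $\LL\Ric_g=0$ up to a negligible error. It corresponds to delaying the whole flow. To delay only the front, we subtract its outer part. Write
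$$\Ric_\gamma=B\mathsf n^2+4B'\ell^2d\theta^2+\mathsf n\odot\beta+k,$$
and define the smooth tensors
$$\Upsilon=B'g_\Sigma+(B-B')\mathsf n^2+\mathsf n\odot\beta+k,\qquad\varphi=\Ric_g-\Upsilon.$$
Then $\ell^2\varphi\in\frac12e^{-\zeta}g_\Sigma+\J^{p-1}$. For a function $\delta(t,x)$, set
$$P\delta=\frac{\mass(\ell^2\LL(\delta\varphi))}{\mass(\ell^2\varphi)}.$$
Let $V=\partial_t\log\mu|_{t=\tau}$, so that $V=-(B+B')$ up to a negligible term. This is the rate at which the area of the tube grows just ahead of the front.

\begin{lemme}\label{operator}
With $Y$ and $\gamma_N$ evaluated at $\tau=t$,
$$P\delta=\partial_t\delta+Y\cdot\nabla\delta-A^{ab}\nabla^2_{ab}\delta-b\cdot\nabla\delta-\tilde V\delta.$$
Here $A-\gamma_N^{-1}$ and $\tilde V-V$ have order $p-3$. The field $b$ has order $-1/2$, and order $0$ outside $\K_2$.
\end{lemme}

\begin{proof}
We have
\begin{equation}\label{leibniz}
\LL(\delta\varphi)=\big((\partial_t-Z-\Delta)\delta\big)\varphi-2\nabla_{\nabla\delta}\varphi+\delta\,\LL\varphi.
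\end{equation}
The foot point of a point with fixed $(\tau,x)$ moves with velocity $Y$, up to order $p-2$. Motion along $\nu$ does not change the foot point. So the first term gives $\partial_t+Y\cdot\nabla-\Delta_{\gamma_N}$, up to the stated corrections. The second term contributes only to $b$. All contributions to $b$ come from a unit derivative of $\gamma$, or from the terms of order $p$ in Proposition \ref{background} (2) divided by $\rho$.

Since $\Ric_\gamma$ solves the linearized outer equation, $\LL\Upsilon$ is localized. Freezing coefficients gives $\ell^2\LL\varphi=\Lc\Upsilon$ modulo $\J^{p-2}$. By \eqref{trace},
$$\mass(\Lc\Upsilon)=\lim_{\zeta\to\infty}\tr_\Sigma\Upsilon=B+B'.$$
Finally $\mass(\ell^2\varphi)=1$ modulo order $p-1$.
\end{proof}

\subsection{A delay coming from infinity}

In the $j$-th stage let $\eta_3(t/t_j)$ be a cutoff supported in $(2,18)$ and equal to $1$ on $[4,16]$. Let $\chi_3(r)$ be supported in $r<4$ and equal to $1$ for $r\leq7/2$. Put
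$$v(t)=\eta_3\,\partial_t\log a(o_j)\big|_{\tau=t},\qquad\Gamma_j=\exp\int_{t_j}^{t_{j-1}}v,\qquad W(t)=\exp\Big(-\int_t^Tv\Big).$$
We have $0\leq v\leq C/t$, and $v\geq\Lambda/t$ for $7\leq t/t_j\leq13$. Hence
$$(13/7)^\Lambda\leq\Gamma_j\leq C,\qquad t^C/C\leq W\leq Ct^{\Lambda/7}.$$

Let $V^0$ be the function $V$ computed for $\gamma^0$. Its value at $o_j$ is $\partial_t\log a$, and $V-V^0$ has order $0$. By \eqref{transport} there is $f\in\rho S^{-1}$, independent of $x$ for $r\geq4$, with
$$Y^0\cdot\nabla f=\eta_3\chi_3\big(V^0-V^0(o_j)\big).$$
Conjugating $P$ by $e^f=1+o(1)$ replaces $\tilde V$ by
\begin{equation}\label{potential}
v(t)\chi_3(r)+O(t^{-2/3}).
\end{equation}
By the maximum principle, bounded solutions of $P\delta=0$ satisfy
\begin{equation}\label{growth}
\sup|\delta(t)|\leq C\frac{W(t)}{W(t')}\sup|\delta(t')|\qquad(t'\leq t).
\end{equation}

Set $D_t=\partial_t+Y\cdot\nabla$ and $\lambda=t^{p/2+1}$. Let $\V^k$ be the class of functions on $N\times(0,T]$ such that
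\begin{itemize}
\item $|\nabla^iD_t^l\delta|\leq C_{i,l,\varepsilon}Wt^{k-\varepsilon}\lambda^{-i-2l}$ for all $i,l$ and all $\varepsilon>0$;
\item for each $s>25$, $\delta$ is $O(t^\infty)$ with all derivatives on $\{y\leq y_j-s\}$ during the $j$-th stage.
\end{itemize}
By the second condition, only the region where $\vartheta=\tau$ matters in estimates. Since $|\nabla Y|\leq C\rho^{-1}t^{-1/2}\ll\lambda^{-2}$, the operator $P$ has bounded coefficients at the scale $\lambda$ in coordinates moving with $Y$. So Schauder estimates apply at that scale.

\begin{lemme}\label{signal}
There is an absolute constant $C_0$ such that the following holds when $\Lambda$ is larger than an absolute constant and $T$ is small.
\begin{enumerate}
\item There is $\delta\in\V^{-C_0}$ with $P\delta=0$, such that $\delta\geq W/C$ on $\{|x-o_{j-1}|\leq6\}\times[30t_j,t_{j-1}]$ for all large $j$.
\item If $f\in\V^k$ and $k\geq0$, then $P\delta'=f$ has a solution $\delta'\in\V^{k+1}$.
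\end{enumerate}
\end{lemme}

\begin{proof}
We use the form \eqref{potential} of the equation. Let $\delta\geq0$ be a bounded solution and put $n_j=\sup\delta(19t_j)$. For an absolute constant $\theta_0$ chosen below, we show that for large $j$ the condition
\begin{equation}\label{cone}
\delta(19t_j)\geq\theta_0n_j\quad\text{on }\{|x-o_j|\leq1\}
\end{equation}
passes from $j$ to $j-1$. Here $o(1)$ refers to $j\to\infty$.

\emph{Contraction.} On $[19t_j,t_{j-1}]$ we have $Y=0$ and $v=0$, so $\delta\leq(1+o(1))n_j$. Outside $[23t_j,27t_j]$ the metric is Euclidean for $|y-y_j|\leq20$. Fixed bump functions are then barriers up to $o(1)$. So local upper and lower bounds persist up to $o(n_j)$ on slightly smaller sets.

During $[23t_j,27t_j]$, the metric on $|y-y_j|\leq22$ is $t_j^{\eta_2}$ times a fixed flat metric. For that metric the region is a cylinder of circumference $20$, whose length tends to infinity in both directions. The total diffusion time $\int t_j^{-\eta_2}dt$ tends to $1$, and the lower order terms of $P$ have total effect $o(1)$. So up to $o(n_j)$, on bounded sets, this period acts by the heat kernel $H$ of the flat cylinder at time $1$.

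For $x,x'$ in a bounded set and $0\leq u\leq n_j$, the Cauchy--Schwarz inequality gives
$$\int H(x,\cdot)u\leq\Big(n_j\int\frac{H(x,\cdot)^2}{H(x',\cdot)}\Big)^{1/2}\Big(\int H(x',\cdot)u\Big)^{1/2}.$$
Let $m_-$ and $m_+$ be the infimum and supremum of $\delta$ on $\{|x-o_{j-1}|\leq6\}\times[30t_j,t_{j-1}]$. From \eqref{cone} and this inequality we obtain absolute constants $c_0,C_1$ with
\begin{equation}\label{hop}
m_-\geq c_0\theta_0n_j,\qquad m_+\leq C_1\sqrt{m_-n_j}.
\end{equation}

\emph{Amplification.} Consider $[t_{j-1},19t_{j-1}]$, and put $\Gamma(t)=\exp\int_{t_{j-1}}^tv$. Let $\phi_+(r)$ increase from $0$ to $1$ on $[5,6]$, and let $\phi_-(r)$ decrease from $1$ to $0$ on $[3,7/2]$. We have $Y\cdot\nabla\phi_+=0$ and $Y\cdot\nabla\phi_-\leq0$, and both functions are constant on $\K_2$. Therefore, up to $o(n_j)$,
$$\Gamma(t)m_-\phi_-\leq\delta\leq\Gamma(t)m_++n_j\phi_+.$$
Take $\theta_0=c_0/(C_1+2)^2$, and $\Lambda$ so large that $\Gamma_{j-1}\geq(c_0\theta_0)^{-1/2}$. Then
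$$n_{j-1}\leq(C_1+1+o(1))\,\Gamma_{j-1}\sqrt{m_-n_j},$$
while $\delta(19t_{j-1})\geq(1-o(1))\Gamma_{j-1}m_-$ for $r\leq3$. With \eqref{hop}, this proves \eqref{cone} for $j-1$. It also gives
\begin{equation}\label{gain}
n_{j-1}\geq\tfrac12c_0\theta_0\,\Gamma_{j-1}n_j.
\end{equation}

Now start from a bump function at $o_J$ at time $19t_J$, normalized so that $n_{j_1}=1$ for a fixed large $j_1$. By \eqref{growth} and \eqref{gain},
$$W(t_j)/C\leq n_j\leq CW(t_j)\,t_j^{-C_0},\qquad C_0=\tfrac14\log\frac2{c_0\theta_0},$$
uniformly in $J$. Letting $J\to\infty$ gives $\delta$, and \eqref{hop} gives its lower bound. For (2), use Duhamel's formula from $t=0$, which converges by \eqref{growth}. In both cases Schauder estimates give the derivative bounds.

It remains to check the second condition defining $\V^k$. Fix $25<s'<s$. On $\{y\leq y_j-s'\}\times(0,t_{j-1}]$, we have $Y=0$, the metric is Euclidean, and the source is $O(t_j^\infty)$. Up to that error, a multiple of
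$$\exp\big((y-y_j+s')/\sqrt{t_j}+Ct/t_j+Ct^{1/3}\big)$$
is a barrier there. It is $O(t_j^\infty)$ for $y\leq y_j-s$.
\end{proof}

We now fix an integer $p\geq2C_0+20$, and then $\Lambda\geq50p$ large enough for Lemma \ref{signal}. In particular $W\leq Ct^{7p}$.

\subsection{Delaying the front}

Let $\W^k$ be the class of localized tensors whose coefficients have their $\zeta$-derivatives in $e^{-3\zeta/4}\V^k$. For tensor coefficients, $D_t$ is the Lie derivative. We work modulo $O(t^\infty)$.

In rescaled units, the operators $D_t$ and $\Delta_N$ now cost $\rho^2\lambda^{-2}=t^{p-2}$. Freezing coefficients as in \eqref{frozen} therefore gives
\begin{equation}\label{stable}
\ell^2\LL c+\Lc c\in\W^{k+p-2}\qquad(c\in\W^k).
\end{equation}
For $\delta'\in\V^k$, the terms $D_t\delta'$ and $\Delta_{\gamma_N}\delta'$ in \eqref{leibniz} multiply $\varphi$ itself. The other terms cost at most $\lambda^{-1}t^{-1/2}$. Hence
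\begin{equation}\label{mode}
\ell^2\big(\LL(\delta'\varphi)-(P\delta')\varphi\big)\in\W^{k-p/2-2},
\end{equation}
and this tensor has mass zero by the definition of $P$.

\begin{prop}\label{delay}
For every $m$ and $\sigma\in[0,1]$ there is an $O(2)$-invariant tensor
$$h_\sigma\in\sigma\delta\varphi+\ell^{-2}\W^1$$
such that $|\nabla^i(\LL h_\sigma-Q(h_\sigma))|\leq C_it^m$ for all $i$.
\end{prop}

\begin{proof}
Since $P\delta=0$, \eqref{mode} and Lemma \ref{inverse} give $c\in\W^{-C_0-p/2-2}$ with $\Lc c=\ell^2\LL(\sigma\delta\varphi)$. Put $h=\sigma\delta\varphi+c$. Then $|h|\leq Ct^{4p}$, and by \eqref{stable} the residual
$$\mathcal R=\ell^2(\LL h-Q(h))$$
lies in $\W^k$ with $k=p/2-4-C_0\geq1$.

Suppose in general that $\mathcal R\in\W^k$ with $k\geq1$. By Lemma \ref{signal} (2), solve
$$P\delta'=-\mass(\mathcal R)/\mass(\ell^2\varphi),\qquad\delta'\in\V^{k+1}.$$
Then $\mathcal R+\ell^2\LL(\delta'\varphi)$ has mass zero and lies in $\W^{k-p/2-1}$. Write it as $\Lc c'$ by Lemma \ref{inverse}, and add $\delta'\varphi+c'$ to $h$.

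By \eqref{stable}, the linear part of the new residual lies in $\W^{k+p/2-3}$. The change in $\ell^2Q$ lies in $\W^{k+p}$, because $|h|\leq Ct^{4p}$. So each step gains $p/2-3$ orders. We stop when the residual, with all its derivatives at the scale $t^p$, is smaller than a sufficiently high power of $t$. To get the stated bound for all $i$ at once, sum the whole sequence of corrections by Borel's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Exact solutions.} Fix $m\geq m_0(p,2C_*)$ so large that $t^{m-5p}\leq tW$ for small $t$.

We first make the error of $g$ small in $t$ as well as in $\vartheta$. Let $\rho_0=\rho|_{t=0}$, and let $\chi_0$ be a cutoff equal to $1$ near $0$ and supported in $[0,1)$. Successively for $l=0,\dots,m$, add to $g$ the tensor
$$\chi_0(t/\rho_0^2)\,\frac{t^{l+1}}{(l+1)!}\,\partial_t^lE\big|_{t=0}.$$
The total correction $e$ is negligible and vanishes at $t=0$. The new error is negligible and vanishes to order $m$ at $t=0$. For $t\leq\rho_0^2$ it is $O(t^m)$, with all spatial derivatives, by Taylor's formula. For $t\geq\rho_0^2$ the same holds because $\vartheta\leq Ct^{1/(2p)}$.

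The tensor $h_\sigma$ is $O(t^\infty)$ except where $\vartheta$ is comparable to $t$, and there $e$ is $O(t^\infty)$. So by \eqref{deturck}, the pair
$$(g+e+h_\sigma,\ Z+X(h_\sigma))$$
has error $O(t^m)$ with all spatial derivatives. It is smooth up to $t=0$ with initial metric $g(0)$, since $h_\sigma=O(t^\infty)$ on compact sets. For small $T$ it satisfies (a) and (b) with the constant $2C_*$.

Lemma \ref{stab} now gives complete $O(2)$-invariant pairs $(g_\sigma,Z_\sigma)$ on a common interval $[0,T]$, with
$$E(g_\sigma,Z_\sigma)=0,\qquad g_\sigma(0)=g(0),\qquad|\Rm|\leq Ct^{-2p}.$$

\emph{No trajectory escapes.} The function $dz(Z_\sigma)$ is bounded. Let $\hat y(y)$ be a proper function with bounded derivative, which is constant on each interval $|y-y_j|\leq11/2$. On the support of $d\hat y$, the field $Y$ vanishes at $t=\tau$. Hence $(1-F)Y$ has order at least $p-2$ there. By Proposition \ref{background} (2), the remaining component of $Z_\sigma$ along $N$ is $O(t^{-\varepsilon})$. Since $|d\hat y|\leq Ct^{-1/2}$, we get
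$$|d\hat y(Z_\sigma)|\leq Ct^{-3/4}.$$
This is integrable in $t$, and $(z,\hat y)$ is proper. So $-Z_\sigma$ generates diffeomorphisms $\Phi^\sigma_t$ of $M$ for $t\in[0,T]$, with $\Phi^\sigma_0=\mathrm{Id}$. The metrics $G_\sigma=(\Phi^\sigma_t)^*g_\sigma$ are smooth complete Ricci flows satisfying (1) and (2).

\emph{The flows are different.} Let $q$ be a point which at time $0$ has $\tau=40t_j$ and $x=(y_j-13/2,0)$. We follow it until the time $t^*=40t_j-\rho^2$, where $\rho$ and $W$ now denote their values at $40t_j$. Up to the last moments the point is at rest in the coordinates $(\tau,x)$, and at time $t^*$ it has $\zeta$ comparable to $1$.

The DeTurck field of a tensor $u(\zeta)g_\Sigma$ vanishes on the model. So by Proposition \ref{delay},
$$|Z_\sigma-Z_0|\leq Ct_j^{1/2}W\rho^{-3}e^{-3\zeta/4}+Ct_j^{m-3p}$$
near the trajectory. In the coordinates $(\tau,x)$, the gradient of the drift and the time derivative of the metric are $O(\rho^{-2}e^{-3\zeta/4}+t_j^{-1})$ there. The integral of this quantity along the trajectory is bounded. By Gronwall's inequality, the points $\Phi^\sigma_{t^*}(q)$ and $\Phi^0_{t^*}(q)$ are at distance $O(t_j^{1/2}W\rho^{-1})$.

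The maps $\Phi^\sigma_t$ commute with $O(2)$, and $\log|\partial_\theta|$ has gradient $O(\rho^{-1})$ near these points. Therefore, at $q$,
$$\log\frac{|\partial_\theta|^2_{G_\sigma(t^*)}}{|\partial_\theta|^2_{G_0(t^*)}}=\sigma\,\frac{\delta e^{-\zeta}}{2\ell^2}+O\big(t_j^{1/2}W\rho^{-2}\big),$$
where the first term is evaluated at $\Phi^0_{t^*}(q)$. By Lemma \ref{signal} (1), the coefficient of $\sigma$ is at least $W\rho^{-2}/C$. So for $\sigma\neq\sigma'$ and all large $j$, the circle through $q$ has different lengths in $G_\sigma(t^*)$ and $G_{\sigma'}(t^*)$. This proves (3).
\end{proof}

\begin{remarque}\label{three}
A delay at time $t$ cannot exceed $t$, so our method needs an amplification rate $V$ larger than $1/t$ on average. This rate is the growth rate of the area of a minimal cylinder ahead of the front. In dimension $3$, the bound $R\geq-3/(2t)$ of \cite{Ch} and the Gauss--Bonnet formula suggest that it is at most $3/(4t)$. We do not know whether complete three-dimensional Ricci flows are unique. We have also made no attempt to optimize the exponent $p$.
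\end{remarque}

\end{document}
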